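# Ergodicity of the Disordered Maxwell–Bloch System: Nonlinearity Destroys Anderson Localization at Positive Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a semilinear hyperbolic system on the line in which two counterpropagating waves interact with infinitely many point two-level atoms. The system is Hamiltonian and has neither damping nor external noise. For random parameters, its linearization exhibits Anderson localization and has infinitely many conserved quantities. We prove that the nonlinear flow is nevertheless weakly mixing, and hence ergodic, with respect to the Gibbs measure. This holds for every realization of the disorder and at every positive temperature, that is, for arbitrarily weak nonlinearity.

## 1 Introduction

### 1.1 Problem setting and main result

We study the Maxwell–Bloch system

$$
(\partial_t+\partial_x)u=\sum_{j\in\mathbb Z}a_js_j\,\delta(x-x_j),\qquad 
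(\partial_t-\partial_x)v=\sum_{j\in\mathbb Z}b_js_j\,\delta(x-x_j), \tag{1.1}
$$

$$
\dot s_j=i\omega_js_j+n_jE_j,\qquad \dot n_j=-\operatorname{Re}(\bar s_jE_j),\qquad E_j=\bar a_ju(x_j,t)+\bar b_jv(x_j,t). \tag{1.2}
$$

The waves $u,v$ are complex-valued, and their values at $x_j$ are the means of the one-sided limits. The state $S_j=(s_j,n_j)$ of the $j$-th atom, also called its spin, lies on the sphere
$$\mathbb S=\{(s,n)\in\mathbb C\times\mathbb R:\ |s|^2+n^2=1\}.$$
The positions $x_j$, detunings $\omega_j\in\mathbb R$ and couplings $a_j,b_j\in\mathbb C$ form the disorder.

It is widely expected, but unproved, that weak nonlinearity restores ergodicity in an extended Hamiltonian system at positive temperature whose linear part is Anderson localized. Our aim is to prove this for (1.1)–(1.2). We impose two conditions.

**(H1)** The sequence $x_j$ is strictly increasing, $x_j\to\pm\infty$ as $j\to\pm\infty$, and $a_jb_j\neq0$ for all $j$.

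**(H2)** The function $A(L)=\sum_{|x_j|\le L}|a_j|^2$ satisfies $\liminf_{L\to\infty}A(L)/L<\infty$.

These conditions hold almost surely, for example, for lattice or Poisson positions and independent, identically distributed, nonzero, square integrable couplings. Nothing is required of the $\omega_j$.

Write $z\cdot w=\operatorname{Re}(\bar zw)$ and $\ell_j=x_{j+1}-x_j$. Fix an inverse temperature $\beta>0$. By a *Brownian motion* we mean a complex one whose real and imaginary parts are independent with variance $t/\beta$. A *white noise* is its derivative. Let $m$ be the probability measure on $\mathbb S$ with density proportional to $e^{-\beta n}$. Under the *Gibbs measure* $\mu$, the fields $u,v$ are white noises, each $S_j$ has law $m$, and all of these are independent.

To interpret the system for such data, we integrate along characteristics. Let $X_j,Y_j$ be time primitives of the incoming waves $u(x_j-0,t)$, $v(x_j+0,t)$. Let $\hat X_j,\hat Y_j$ be time primitives of the outgoing waves $u(x_j+0,t)$, $v(x_j-0,t)$. We call these functions *signals* and use only their increments. Then (1.1) reads

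$$
d\hat X_j=dX_j+a_js_j\,dt,\qquad d\hat Y_j=dY_j+b_js_j\,dt, \tag{1.3}
$$

$$
dX_{j+1}(t+\ell_j)=d\hat X_j(t),\qquad dY_j(t+\ell_j)=d\hat Y_{j+1}(t). \tag{1.4}
$$

For $c\in\mathbb C$ let $R(c)$ be the vector field $\dot s=nc$, $\dot n=-s\cdot c$ on $\mathbb S$. It is real-linear in $c$ and generates rotations about a horizontal axis. Let $J$ be the vector field $\dot s=is$, $\dot n=0$. Then (1.2) reads

$$
dS_j=\omega_jJ\,dt+\tfrac12\big(|a_j|^2+|b_j|^2\big)R(s_j)\,dt+R\big(\bar a_j\circ dX_j+\bar b_j\circ dY_j\big). \tag{1.5}
$$

We understand (1.5) in the Stratonovich sense, which is the interpretation selected by smoothing the signals. All randomness comes from the initial state.

**Theorem 1.1.** *Assume* (H1). *Solving* (1.3)–(1.5) *successively over short time intervals gives a global solution for $\mu$-almost every initial state. The solution maps $\Theta_t$, $t\ge0$, form a semiflow that preserves $\mu$.*

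Our main result is the following.

**Theorem 1.2.** *Assume* (H1) *and* (H2), *and let $\beta>0$ be arbitrary.*

(i) *The semiflow $\Theta_t$ is weakly mixing: for all $F,G\in L^2(\mu)$,*
$$
\lim_{T\to\infty}\frac1T\int_0^T\Big|\int F\,(G\circ\Theta_t)\,d\mu-\int F\,d\mu\int G\,d\mu\Big|\,dt=0 .
$$
*In particular, it is ergodic. Every measurable conserved quantity is constant almost everywhere, and for each $j$ the time average of $n_j(t)$ converges almost surely to the thermal value $1/\beta-\coth\beta$.*

(ii) *If $\mu'$ is a probability measure absolutely continuous with respect to $\mu$, and $G$ is bounded and measurable, then*
$$
\lim_{T\to\infty}\frac1T\int_0^T\Big|\int G\circ\Theta_t\,d\mu'-\int G\,d\mu\Big|\,dt=0 .
$$

Section 2 discusses earlier work and shows that the linearized system is localized. Theorem 1.1 is proved in Section 3. Section 4 derives the main estimate, and Section 5 deduces Theorem 1.2 from it.

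## 2 Motivation and comments

### 2.1 Our setting

System (1.1)–(1.2) is the classical counterpart of the standard model of atoms in a waveguide [7, Eq. (1)], with retardation retained. Its formal Hamiltonian is
$$
H=\frac12\int\operatorname{Im}(\bar v\,\partial_xv-\bar u\,\partial_xu)\,dx+\sum_j\big(\omega_jn_j+\operatorname{Im}(\bar E_js_j)\big).
$$
It also conserves the excitation number
$$N=\frac12\int(|u|^2+|v|^2)\,dx+\sum_jn_j.$$
The equations are written in a frame rotating at the optical frequency. In this approximation the physical energy is a multiple of $N$ to leading order. Accordingly, $\mu$ is the measure with formal density $e^{-\beta N}$.

Rescale $u,v,s_j$ by $\beta^{-1/2}$. On the lower hemisphere, where $m$ concentrates for large $\beta$, equation (1.2) becomes
$$\dot s_j=i\omega_js_j-(1-\beta^{-1}|s_j|^2)^{1/2}E_j.$$
Thus the temperature $1/\beta$ measures the strength of the nonlinearity. The linearized system consists of (1.1) and

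$$
\dot s_j=i\omega_js_j-E_j. \tag{2.1}
$$

### 2.2 Localization and nonlinearity

At finite total energy, localized quasi-periodic motions can survive a nonlinear perturbation [3, 8]. At positive temperature, heuristic and numerical work predicts that localization is destroyed [2, 17]; see also the introduction of [5].

The rigorous results we know at positive temperature bound the effect of the nonlinearity from above. Huveneers [12] showed that the conductivity of weakly coupled disordered chains is smaller than any power of the coupling. De Roeck, Huveneers and Prośniak [5] showed that decorrelation in the disordered Klein–Gordon chain takes longer than any power of the inverse nonlinearity. These results leave open whether relaxation ever takes place.

Ergodicity is known for certain finite nonlinear systems coupled to linear reservoirs [6, 13]. It is also known for the homogeneous sinh-Gordon equation on the line, where the proof uses integrability [15]. To our knowledge, Theorem 1.2 is the first proof of ergodicity for an infinite nonlinear Hamiltonian system whose linearization is Anderson localized.

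For quantum systems, Gornyi, Mirlin, Müller and Polyakov [10] argued that localization is unstable in a continuum, because the localization length grows without bound at high energy. Our proof also relies on high frequencies. Fayard, Henriet, Asenjo-Garcia and Chang [7] proposed a many-body localized phase for quantum atoms in a waveguide. Their numerical evidence concerns a model without retardation and without a thermal field, so Theorem 1.2 does not contradict it.

We do not treat quantum atoms or lattice models such as the Klein–Gordon chain. We obtain neither strong mixing nor a rate of relaxation.

### 2.3 Our approach

We follow the solution along the characteristics $t-x=\xi$. In the variable $\xi$, a right-moving signal acts on all atoms simultaneously. This is the cascade picture of quantum optics [4, 9].

In equilibrium, the signal leaving a block of atoms is again Brownian. This is a version of Burke's output theorem [11, 16], and we propagate it along space-time paths as in [1].

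Integrals against the incoming signal are forward martingales, and integrals against the outgoing signal are backward martingales, in the spirit of Lyons and Zheng [14]. A conserved quantity is almost orthogonal to both.

The two real components of the signal act through vector fields that do not commute. This is where the nonlinearity enters. Brackets are used in the same spirit for finite chains with reservoirs [6]. In our setting, however, following a solution for time $T$ involves all atoms within distance about $T$, and this costs a factor $A(T)^{1/2}$. The martingale estimate gains a factor $T^{-1/2}$, so under (H2) we can afford exactly one bracket.

That bracket shows that conserved quantities are invariant under a simultaneous rotation of all atoms about the vertical axis. A jump relation for the left-moving wave then removes their dependence on each individual atom.

### 2.4 Localization for the linearized system

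The next example shows that Theorem 1.2 applies to parameters for which the linear system is localized. It is not used later.

**Example 2.1.** Let $x_j=j$, $a_j=g>0$ and $b_j=ge^{i\theta_j}$. Let all $\theta_j,\omega_j$ be independent. Suppose that the $\theta_j$ are uniform on $[0,2\pi]$ and that the $\omega_j$ have a common bounded density with compact support.

System (1.1), (2.1) defines a unitary group $e^{it\mathcal H}$ on $L^2(\mathbb R)\oplus L^2(\mathbb R)\oplus\ell^2(\mathbb Z)$. Let $\mathbf e_j$ be the $j$-th basis vector of $\ell^2(\mathbb Z)$. *We claim that, almost surely, the spectral measure of every $\mathbf e_j$ is pure point.*

Consider solutions proportional to $e^{i\eta t}$ with $\eta\in\mathbb R$. Between atoms, $u$ and $v$ only change their phases. Across the $j$-th atom, $(u,v)$ is multiplied by
$$
\begin{pmatrix}1+i\kappa_j& i\kappa_je^{-i\theta_j}\\ -i\kappa_je^{i\theta_j}&1-i\kappa_j\end{pmatrix},\qquad \kappa_j=\frac{g^2}{\eta-\omega_j}.
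$$
This matrix has determinant one and preserves $|u|^2-|v|^2$. The logarithm of its norm is integrable.

If $|u|=|v|$, then $|u|$ is multiplied by $|1+i\kappa_j+i\kappa_je^{-i\theta_j}v/u|$. These factors are independent and identically distributed, since $\theta_j$ is uniform. By Jensen's formula their logarithms have mean $\frac12\mathbb E\log(1+\kappa_j^2)>0$. Hence the Lyapunov exponent is positive.

By the multiplicative ergodic theorem [18], there is almost surely a nonzero exponentially decaying solution on $x>0$, and another on $x<0$. Their atomic components also decay, because $gs_j$ is the jump of $u$ at $x_j$.

The two jump conditions at $x_0$ are linear in the amplitudes of these two solutions and in $s_0$. They therefore have a nontrivial solution. This gives $\psi\ne0$ with $(\mathcal H-\eta)\psi=c\,\mathbf e_0$, and $c\neq0$ unless $\eta$ is an eigenvalue. By Fubini's theorem, almost surely
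$$
\sup_{\varepsilon>0}\|(\mathcal H-\eta-i\varepsilon)^{-1}\mathbf e_0\|<\infty\quad\text{for almost every }\eta .
$$
The Simon–Wolff theorem [19] states that, under this condition, the spectral measure of $\mathbf e_0$ for $\mathcal H+\alpha\langle\mathbf e_0,\cdot\rangle\mathbf e_0$ is pure point for almost every $\alpha$. This perturbation only shifts $\omega_0$, which has a density. The claim follows for $j=0$, and for all $j$ by translation.

The Gibbs measure of the linear system is white noise on this Hilbert space. The modulus of the coefficient of each eigenvector is a nonconstant conserved quantity, and there are infinitely many eigenvectors. So the linear flow is not ergodic, whereas the nonlinear flow is ergodic for every $\beta$.

## 3 Construction of the flow

In this section and in Lemma 4.1 the couplings are allowed to vanish.

### 3.1 Auxiliary statements

Since $R(c)n=-s\cdot c$, the operator
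$$
D(c)=R(c)+\beta\,s\cdot c
$$
equals $e^{\beta n}R(c)e^{-\beta n}$. Rotations preserve area. Hence, for smooth $\psi$,

$$
\int D(c)\psi\,dm=0,\qquad \int J\psi\,dm=0. \tag{3.1}
$$

With $s=s'+is''$ we have $R(1)=n\partial_{s'}-s'\partial_n$ and $R(i)=n\partial_{s''}-s''\partial_n$. Therefore $[R(1),R(i)]=-J$. As $Jn=0$, it follows that

$$
[D(c),D(ic)]=-|c|^2J. \tag{3.2}
$$

**Lemma 3.1.** *Consider* (1.3), (1.5) *for one atom on $[0,\tau]$. Suppose that $S(0),X,Y$ are independent, $S(0)$ has law $m$, and $X,Y$ are Brownian. Then $S(\tau),\hat X,\hat Y$ have the same joint law as $S(0),X,Y$.*

*Proof.* The generator of (1.5) is
$$
\mathcal L=\omega J+\frac{|a|^2+|b|^2}{2\beta}\big(D(1)R(1)+D(i)R(i)\big).
$$
For smooth $k_1,k_2:[0,\tau]\to\mathbb C$ put
$$
\mathcal E_t=\exp\Big(\beta\int_0^t(k_1\cdot d\hat X+k_2\cdot d\hat Y)-\frac\beta2\int_0^t(|k_1|^2+|k_2|^2)\,dt'\Big).
$$
By (1.3) and Itô's formula, the drift of $\mathcal E_t\psi(S(t))$ is $\mathcal E_t(\mathcal L_t\psi)(S(t))$, where
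$$\mathcal L_t=\mathcal L+D(\bar ak_1+\bar bk_2).$$

Given a smooth $\psi$, let $w$ be the smooth solution of $\partial_tw+\mathcal L_tw=0$, $w(\tau)=\psi$, provided by the Feynman–Kac formula. Then $\mathcal E_tw(t,S(t))$ is a martingale. By (3.1), $\int w(t)\,dm$ is constant. Consequently,
$$
\mathbb E[\mathcal E_\tau\psi(S(\tau))]=\int w(0)\,dm=\int\psi\,dm .
$$
These identities, for all $k_1,k_2,\psi$, determine the joint law and identify it as the stated product. $\square$

### 3.2 Cuts

A *cut* over an interval of integers is a sequence of times $(t_j)$ with $|t_{j+1}-t_j|\le\ell_j$. Its *data* are the spins $S_j(t_j)$ and, for each pair of neighbours in the interval, the signals in transit between them:
$$
X_{j+1}\ \text{ on }[t_{j+1},\,t_j+\ell_j],\qquad Y_j\ \text{ on }[t_j,\,t_{j+1}+\ell_j].
$$
We say that the data are *in equilibrium* if all these objects are independent, the spins have law $m$, and the signals are Brownian.

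The data of the flat cut $t_j\equiv t$ over $\mathbb Z$ form the state at time $t$. For this cut, equilibrium means that the state has law $\mu$.

*Proof of Theorem 1.1.* A *move* replaces one $t_j$ by $t_j+\tau$, and it is allowed if the result is again a cut. In that case $X_j,Y_j$ on $[t_j,t_j+\tau]$ belong to the data. Solving (1.5) and using (1.3)–(1.4) produces the data of the new cut. By Lemma 3.1, moves preserve equilibrium.

Let $(t_j)\le(t'_j)$ be cuts over $\mathbb Z$ that differ at finitely many places. Let $\delta$ be the least of the gaps $\ell_k$ adjacent to those places. Among the indices with $t_j<t_j'$, choose one with the smallest $t_j$ and advance it by $\min(\delta,t'_j-t_j)$. This move is allowed, and finitely many such moves lead to $(t_j')$.

Almost surely, the outcome does not depend on the sequence of moves. By the flow property of (1.5), moves can be subdivided, so we may assume that two given sequences consist of the same moves. An allowed move stays allowed when other atoms advance. Two allowed moves at different atoms use disjoint parts of the data and commute. Hence the first move of one sequence can be brought to the front of the other, and we conclude by induction.

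By (H1), every finite cut with nonnegative times extends to a cut over $\mathbb Z$ that vanishes for large $|j|$. This defines the solution for all $t\ge0$ and shows that the data of each such cut are in equilibrium. Flat cuts give the invariance of $\mu$. Independence of the order of moves gives the semiflow property. $\square$

By Kolmogorov's theorem, the solution extends to a stationary process on all $t\in\mathbb R$. We realize it on its path space $(\Omega,\mathbb P)$, with time shifts $\vartheta_t$. The paths are continuous, so the shifts act strongly continuously on $L^2(\mathbb P)$. From now on, $\|\cdot\|$ denotes the $L^2$ norm.

**Lemma 3.2.** (i) *The data of every finite cut are in equilibrium.*

(ii) *Let $(t_j)$ be a cut over $[p,q]$. Let $(t'_j)$ be a cut over a subinterval on which*
$$
t_j\le t'_j\le\min\{t_p+x_j-x_p,\ t_q+x_q-x_j\}.
$$
*Then the data of $(t'_j)$ are a function of the data of $(t_j)$. This function involves only the couplings and detunings of the atoms $p<j<q$.*

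*Proof.* Part (i) follows from the construction and stationarity. For (ii), extend $(t'_j)$ to $[p,q]$ by
$$\max\Big\{t_j,\ \max_k\big(t'_k-|x_j-x_k|\big)\Big\}.$$
The extension is a cut above $(t_j)$ with the same end values. It is therefore reached by moves at interior atoms. $\square$

## 4 Evolution along characteristics

### 4.1 The state on a characteristic

Let $Z(\xi)$ denote the data of the cut $t_j=\xi+x_j$. This cut carries no right-moving signal. We join its left-moving signals into one path $B_\xi$ by setting
$$
dB_\xi(y)=dY_j(\xi+y-x_j),\qquad 2x_j\le y\le2x_{j+1}.
$$
Thus $Z(\xi)=\big((S_j(\xi+x_j))_j,B_\xi\big)$. By Lemma 3.2, its law $\nu$ is the product of $m^{\otimes\mathbb Z}$ and white noise. We write $Z_{[p,q]}$ for the data over $[p,q]$. For a function $h$ of the state we abbreviate $h(\xi)=h(Z(\xi))$.

Put $\langle B,\chi\rangle=\int\chi\cdot dB$ for $\chi\in C_c^\infty(\mathbb R;\mathbb C)$. By (1.3)–(1.4), $dB_\xi$ moves to the left at unit speed and picks up $b_js_j$ at $y=2x_j$. Hence

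$$
\frac{d}{d\xi}\langle B_\xi,\chi\rangle=-\langle B_\xi,\chi'\rangle+\sum_j\chi(2x_j)\cdot b_js_j(\xi+x_j). \tag{4.1}
$$

A *test function* is a function $\psi\,e^{i\langle B,\chi\rangle}$, where $\psi$ is a smooth function of finitely many spins. Test functions span a dense subspace of $L^2(\nu)$.

Let $R_j,D_j,J_j$ act on the $j$-th spin. For a given interval $[p,q]$ and $e\in\mathbb C$, set
$$
V(e)=\sum_{j=p}^qD_j(\bar a_je).
$$
For a signal attached to the $j$-th atom, $\Delta$ denotes its increment over $[x_j,x_j+\tau]$.

**Lemma 4.1.** *Let $h$ be a test function that involves only the spins in $[p,q]$, and let $p\le j\le q$. As $\tau\downarrow0$, weakly in $L^2(\mathbb P)$,*

$$
\frac\beta\tau\Big[h(\tau)\,e\cdot\Delta\hat X_q-h(0)\,e\cdot\Delta X_p\Big]\rightharpoonup(V(e)h)(0), \tag{4.2}
$$

$$
\frac\beta\tau\Big[h(\tau)\,e\cdot\Delta\hat Y_j-h(0)\,e\cdot\Delta Y_j\Big]\rightharpoonup(D_j(\bar b_je)h)(0). \tag{4.3}
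$$

*Proof.* For small $\tau$, the inputs of the $k$-th atom on $[x_k,x_k+\tau]$ are Brownian and independent of $S_k(x_k)$. So (1.5) gives
$$
S_k(x_k+\tau)-S_k(x_k)=R(\bar a_k\Delta X_k+\bar b_k\Delta Y_k)+O(\tau)
$$
in every $L^r$ with $r<\infty$.

By (1.4), $\Delta X_{k+1}=\Delta\hat X_k$. Together with (1.3), this gives $\Delta X_k=\Delta X_p+O(\tau)$ and, in $L^2$,

$$
\Delta\hat X_q-\Delta X_p=\tau\sum_{k=p}^qa_ks_k(x_k)+o(\tau),\qquad \Delta\hat Y_j-\Delta Y_j=\tau b_js_j(x_j)+o(\tau). \tag{4.4}
$$

Taylor's formula and (4.1) yield, in $L^4$,

$$
h(\tau)-h(0)=\sum_{k=p}^q\big(R_k(\bar a_k\Delta X_p+\bar b_k\Delta Y_k)h\big)(0)+O(\tau). \tag{4.5}
$$

Apply Lemma 3.2 (i) to the cut that equals $x_k$ on $[p,q]$ and is constant on either side. It shows that $X_p(x_p+\cdot)$ and $Y_k(x_k+\cdot)$, $p\le k\le q$, are independent Brownian motions on a short interval.

Let $\zeta_\tau$ be $\beta/\tau$ times the product of the increments of two of their real components. Then $\zeta_\tau$ is bounded in $L^2$. Its mean is $1$ if the components coincide and $0$ otherwise. It is measurable with respect to the $\sigma$-field generated by these motions on $[0,\tau]$. By Blumenthal's law, these $\sigma$-fields decrease to the trivial one. Hence $\zeta_\tau$ converges weakly to its mean.

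Now write the bracket in (4.2) as
$$
(h(\tau)-h(0))\,e\cdot\Delta X_p+h(\tau)\,e\cdot(\Delta\hat X_q-\Delta X_p),
$$
and multiply by $\beta/\tau$. By (4.5), the first term converges weakly to $\sum_kR_k(\bar a_ke)h$. By (4.4), the second converges to $\beta\sum_k(s_k\cdot\bar a_ke)h$. This proves (4.2). The same decomposition proves (4.3), where only the term with $\Delta Y_j$ in (4.5) contributes. $\square$

### 4.2 The main estimate

Define $\mathcal J=\sum_j|a_j|^2J_j$. On a test function this sum is finite.

**Theorem 4.2.** *For each test function $G$ there is a constant $C_G$ with the following property. Suppose that $G$ and $\Phi\in L^2(\nu)$ depend only on $Z_{[-r,r]}$. Let $T>0$, $\lambda\in\mathbb R$ and $L\ge T+3\max(|x_{-r}|,|x_r|)$. Then*

$$
\Big|\frac1T\int_0^Te^{i\lambda\xi}\,\mathbb E\big[\Phi(0)\,(\mathcal JG)(\xi)\big]\,d\xi\Big|\le C_G\Big(\frac{1+A(L)}{T}\Big)^{1/2}\big\|\Phi(0)-e^{-i\lambda T}\Phi(T)\big\|. \tag{4.6}
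$$

*The constant $C_G$ does not depend on $\Phi,r,T,L,\lambda$.*

*Proof. Step 1. Reduction to finitely many atoms.* Let $[p,q]$ be the set of indices with $|x_j|\le L$. Apply Lemma 3.2 to the flat cut at time $x_{-r}$ over $[p-1,q+1]$. It shows that the law of $(Z_{[-r,r]}(\xi))_{0\le\xi\le T}$ does not depend on the couplings outside $[p,q]$.

Both sides of (4.6) are determined by this law. We may therefore set $a_j=b_j=0$ for $j\notin[p,q]$ and work with the stationary solution of that system.

*Step 2. Independence of the boundary signals.* Put
$$
X(\xi)=X_p(\xi+x_p),\qquad Y(\xi)=Y_q(\xi+x_q),\qquad \hat X(\xi)=\hat X_q(\xi+x_q).
$$
Consider the cut that equals $\xi+x_j$ on $[p,q]$ and is constant on either side. Outside $[p,q]$ the signals now propagate freely. Hence Lemma 3.2 (i) gives the following property.

**(a)** The state $Z_{[p,q]}(\xi)$, the increments of $X$ after $\xi$, the increments of $Y$ after $\xi$, and the increments of $\hat X$ before $\xi$ are independent. The three signals are Brownian.

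Advancing the atoms $p,\dots,q$ repeatedly, in this order and by small steps, gives a second property.

**(b)** For $\xi'\ge\xi$, the state $Z_{[p,q]}(\xi')$ and the increments of $\hat X$ on $[\xi,\xi']$ are functions of $Z_{[p,q]}(\xi)$ and the increments of $X,Y$ on $[\xi,\xi']$.

*Step 3. Forward and backward martingales.* Let $h$ be a test function of $Z_{[p,q]}$, and let $|e|=1$. Divide $[0,T]$ into equal steps with endpoints $\xi_k=k\tau$. Define
$$
M=\sum_ke^{i\lambda\xi_k}h(\xi_k)\;e\cdot\big(X(\xi_{k+1})-X(\xi_k)\big),
$$
$$
\hat M=\sum_ke^{i\lambda\xi_k}h(\xi_{k+1})\;e\cdot\big(\hat X(\xi_{k+1})-\hat X(\xi_k)\big).
$$

By (a) and (b), the $k$-th increment of $X$ is independent of the pair $(\Phi(0),h(\xi_k))$. Therefore $\mathbb E[\Phi(0)M]=0$.

Likewise, the $k$-th increment of $\hat X$ is jointly independent of all the states $Z_{[p,q]}(\xi)$ with $\xi\ge\xi_{k+1}$ and all later increments of $\hat X$. So the terms of $\hat M$ are orthogonal, and
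$$
\mathbb E[\Phi(T)\hat M]=0,\qquad\|\hat M\|^2=T\|h\|^2/\beta .
$$
With $\Xi=\Phi(0)-e^{-i\lambda T}\Phi(T)$ we obtain

$$
\big|\beta\,\mathbb E[\Phi(0)(\hat M-M)]\big|=\beta\,\big|\mathbb E[\Xi\,\hat M]\big|\le\sqrt{\beta T}\,\|h\|\,\|\Xi\|. \tag{4.7}
$$

Let $K_\tau$ be the left-hand side of (4.2). By stationarity,
$$
\beta\,\mathbb E[\Phi(0)(\hat M-M)]=\tau\sum_ke^{i\lambda\xi_k}\,\mathbb E[\Phi(-\xi_k)K_\tau].
$$
The set $\{\Phi(-\xi):0\le\xi\le T\}$ is compact in $L^2(\mathbb P)$. The weak convergence (4.2) is thus uniform on this set. Letting $\tau\to0$ in (4.7) gives

$$
\Big|\int_0^Te^{i\lambda\xi}\,\mathbb E\big[\Phi(0)\,(V(e)h)(\xi)\big]\,d\xi\Big|\le\sqrt{\beta T}\,\|h\|\,\|\Xi\|. \tag{4.8}
$$

*Step 4. The bracket.* Operators attached to different atoms commute. By (3.2),
$$
\mathcal JG=V(i)\big(V(1)G\big)-V(1)\big(V(i)G\big).
$$
Under $\nu$ the variables $s_j$ are independent, centered and bounded by $1$. Hence, for $|e|=1$,
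$$
\|V(e)G\|\le\Big\|\sum_jR_j(\bar a_je)G\Big\|+\beta\,A(L)^{1/2}\sup|G| .
$$
The first term on the right involves only the atoms on which $G$ depends. Applying (4.8) to $h=V(1)G$ and to $h=V(i)G$, and dividing by $T$, proves (4.6). $\square$

## 5 Proof of the main Theorem 1.2

The semiflow $\Theta_t$ is a factor of $\vartheta_t$, so it suffices to prove that $\vartheta_t$ is weakly mixing. By the Koopman–von Neumann theorem, this is equivalent to the following statement. If $F\in L^2(\mathbb P)$ and $\lambda\in\mathbb R$ satisfy

$$
\mathbb EF=0,\qquad F\circ\vartheta_t=e^{i\lambda t}F\quad\text{for all }t, \tag{5.1}
$$

then $F=0$. Fix such an $F$. We proceed through four claims.

**Claim 1.** *There is $f\in L^2(\nu)$ with $F=f(Z(0))$.*

Let $\varepsilon>0$. By Lemma 3.2 (ii), the data of finitely many finite cuts are a function of the data of one finite flat cut at an earlier time. So $F$ can be approximated by functions of finite flat cuts. By (5.1), we may take these cuts at time $0$.

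Choose a function $\Psi$ of the flat cut at time $0$ over $[-r,r]$ such that $\|F-\Psi\|\le\varepsilon$. Fix $T\ge\max(|x_{-r}|,|x_r|)$ and put
$$\Psi_\pm=e^{\mp i\lambda T}\,\Psi\circ\vartheta_{\pm T}.$$
Then $\|F-\Psi_\pm\|\le\varepsilon$.

Choose $p<-r$ such that $2x_p-x_j\le-T$ for $|j|\le r$, and a number $c\le\min(-T,x_p)$. The two cuts
$$
t_j^+=\max(2x_p-x_j,\ x_j),\qquad t_j^-=\max(2x_p-x_j,\ c)
$$
coincide for $j\le p$.

Take $p'$ sufficiently negative and $q$ sufficiently large. By Lemma 3.2 (ii), $\Psi_+$ is then a function of the data of $t^+$ over $[p',q]$. These data consist of $\Sigma=Z_{[p,q]}(0)$ and of the data $\mathcal A$ over $[p',p]$ other than the $p$-th spin.

For sufficiently large $q'$, the same lemma shows that both $\Sigma$ and $\Psi_-$ are functions of the data $\mathcal B$ of $t^-$ over $[p,q']$. By Lemma 3.2 (i), applied to $t^-$, the data $\mathcal A$ and $\mathcal B$ are independent. Therefore $\mathbb E[\Psi_+|\mathcal B]=\mathbb E[\Psi_+|\Sigma]$, and
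$$
\|\Psi_+-\mathbb E[\Psi_+|\Sigma]\|\le\|\Psi_+-\Psi_-\|\le2\varepsilon .
$$
So $F$ lies within $3\varepsilon$ of a function of $Z(0)$. As $\varepsilon$ is arbitrary, Claim 1 follows.

From Claim 1 and (5.1) we get, for every $h\in L^2(\nu)$,

$$
\mathbb E[F\,h(\xi)]=e^{-i\lambda\xi}\int fh\,d\nu. \tag{5.2}
$$

For $\phi\in\mathbb R$, let $\rho_\phi$ multiply each $s_j$ by $e^{i|a_j|^2\phi}$ and leave $B$ and all $n_j$ unchanged. This map preserves $\nu$.

**Claim 2.** *For every $\phi$ we have $f\circ\rho_\phi=f$.*

Let $G$ be a test function and let $\varepsilon>0$. Choose $r$ and $\Phi$ such that $G$ and $\Phi$ depend only on $Z_{[-r,r]}$ and $\|f-\Phi\|\le\varepsilon$. By (5.1),
$$\|\Phi(0)-e^{-i\lambda T}\Phi(T)\|\le2\varepsilon\quad\text{for all }T.$$
By (5.2), the average on the left of (4.6) differs from $\int f\,\mathcal JG\,d\nu$ by at most $\varepsilon\|\mathcal JG\|$.

By (H2), there are a constant $K$ and a sequence $L\to\infty$ along which $A(L)\le KL$. Take $T=L-3\max(|x_{-r}|,|x_r|)$ in Theorem 4.2 and pass to the limit. This gives
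$$
\Big|\int f\,\mathcal JG\,d\nu\Big|\le\varepsilon\big(\|\mathcal JG\|+2C_GK^{1/2}\big).
$$
The factor in brackets does not depend on $\varepsilon$. Hence $\int f\,\mathcal JG\,d\nu=0$ for every test function $G$.

Since $G\circ\rho_\phi$ is again a test function,
$$
\frac{d}{d\phi}\int f\,(G\circ\rho_\phi)\,d\nu=\int f\,\mathcal J(G\circ\rho_\phi)\,d\nu=0 .
$$
Claim 2 follows by density.

**Claim 3.** *Put $\Gamma(\chi)=\int fe^{i\langle B,\chi\rangle}\,d\nu$. Then, for every test function,*

$$
\int f\,\psi\,e^{i\langle B,\chi\rangle}\,d\nu=\Gamma(\chi)\int\psi\,d\nu. \tag{5.3}
$$

Fix $j$. For small $\tau$, the increment $\Delta Y_j$ is the increment of $B_0$ over $I_+=[2x_j,2x_j+\tau]$. The increment $\Delta\hat Y_j$ is the increment of $B_\tau$ over $I_-=[2x_j-\tau,2x_j]$.

Multiply (4.3) by $F$, take expectations and use (5.2). With $c=\bar b_je$, every test function $h$ satisfies

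$$
\int f\,D_j(c)h\,d\nu=\lim_{\tau\downarrow0}\frac\beta\tau\int fh\,\Big[e^{-i\lambda\tau}\,e\cdot B(I_-)-e\cdot B(I_+)\Big]\,d\nu, \tag{5.4}
$$

where $B(I)$ denotes the increment of $B$ over $I$.

Replace $h$ by $h\circ\rho$, where $\rho=\rho_\phi$ with $\phi=\pi/|a_j|^2$. The map $\rho$ preserves $\nu$, $f$ and $B$. So the right-hand side of (5.4) does not change.

On the $j$-th spin, $\rho$ acts as $(s,n)\mapsto(-s,n)$. Therefore
$$D_j(c)(h\circ\rho)=-(D_j(c)h)\circ\rho,$$
and the left-hand side of (5.4) changes sign. Both sides must vanish. Since $b_j\ne0$, we conclude that
$$
\int f\,D_j(c)h\,d\nu=0\qquad\text{for all }c\in\mathbb C .
$$

Take $h=\psi_j(S_j)h'$, where the test function $h'$ does not involve $S_j$. Let $f_j(S_j)$ be the integral of $fh'$ over all variables other than $S_j$. Because $D(c)=e^{\beta n}R(c)e^{-\beta n}$, the last identity says that $R(c)f_j=0$ in the sense of distributions on $\mathbb S$.

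The rotations about horizontal axes generate $SO(3)$, so $f_j$ is constant. Thus
$$\int f\psi_jh'\,d\nu=\int\psi_j\,dm\int fh'\,d\nu.$$
Removing the spins one at a time proves (5.3) when $\psi$ is a product of one-spin functions. The general case follows by density.

**Claim 4.** *The function $\Gamma$ vanishes identically.*

Take $h=e^{i\langle B,\chi\rangle}$ in (5.2) and differentiate at $\xi=0$, using (4.1). The terms containing $s_j$ vanish by (5.3), since $\int s\,dm=0$. With $\chi_t=\chi(\cdot-t)$, what remains is
$$
-i\lambda\Gamma(\chi)=-i\int f\,\langle B,\chi'\rangle\,e^{i\langle B,\chi\rangle}\,d\nu=\frac d{dt}\Gamma(\chi_t)\Big|_{t=0}.
$$
Applying this to every translate of $\chi$ gives $\Gamma(\chi_t)=e^{-i\lambda t}\Gamma(\chi)$.

As $t\to\infty$, the support of $\chi_t$ leaves every bounded set. Hence $e^{i\langle B,\chi_t\rangle}$ converges weakly in $L^2(\nu)$ to a constant. Since $\int f\,d\nu=0$, we get $\Gamma(\chi_t)\to0$. But $|\Gamma(\chi_t)|=|\Gamma(\chi)|$, so $\Gamma(\chi)=0$.

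By Claims 3 and 4, the integral of $f$ against every test function is zero. Hence $F=0$, and weak mixing is proved.

The assertion on time averages in part (i) follows from Birkhoff's theorem and the identity $\int n\,dm=1/\beta-\coth\beta$. Part (ii) follows from part (i) by approximating $d\mu'/d\mu$ in $L^1(\mu)$ by bounded functions. $\square$
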